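\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Cutoff and hitting-time mixing for the switch chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove cutoff for the switch chain on simple graphs, and on simple bipartite graphs, for every degree sequence with $m$ edges and maximum degree at most $m^\delta$, where $\delta>0$ is an absolute constant. For the usual chain on $d$-regular graphs with $n$ vertices, cutoff occurs at $\frac38dn\log n$. The limit profile is Poisson when $d$ is fixed and Gaussian when $d$ grows. We also show that the graph is asymptotically uniform at the first time by which every initial edge has been removed. The proof extends the comparison of commuting shuffles used by Jain and Nestoridi \cite{JN}. We build a kernel out of star transpositions that approximately intertwines the switch chain with the random transposition walk on half-edges.
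\end{abstract}

\section{Introduction}
The switch chain is the standard Markov chain for sampling a simple graph with prescribed degrees. Each step picks two edges and exchanges their endpoints, unless this would create a loop or a repeated edge. Without that exception the chain would be a quotient of the random transposition shuffle. For that shuffle one knows the cutoff \cite{DS}, the limit profile \cite{Tey}, and that the deck is mixed as soon as every card has been touched \cite{JS}. There are extensions to other conjugacy classes \cite{BSZ,BS,Tey26,SSZZ}. These results rest on conjugacy invariance, which the rejection rule destroys.

Jain and Nestoridi \cite{JN}, building on \cite{Nes}, proved hitting-time mixing for a shuffle that is not conjugacy invariant. They observed that the star transposition kernel commutes with the random transposition kernel, and used this to transfer an explicit approximation from one shuffle to the other.

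In this paper we carry that idea to the switch chain. Its kernel does not commute with random transpositions. However, a random multigraph differs from a simple graph in only a few edges, and these edges can be inserted and removed by star transpositions. This gives an approximate commutation relation, which is accurate enough to transfer the cutoff, the profile and the hitting-time theorem.

\subsection{The switch chain}
Fix a degree sequence $(d_v)$ with $m$ edges and maximum degree $\Delta$. We treat two cases together. In the \emph{general case} the state space is the set of simple graphs with these degrees, and we put $D=2m$. In the \emph{bipartite case} a bipartition is also fixed, the state space is the set of simple bipartite graphs with these degrees, and we put $D=m$. Let $\pi$ be the uniform measure on the state space.

Fix $\alpha\in[\frac14,\frac34]$. With probability $1-\alpha$, the chain $(G_t)_{t\ge0}$ stays put. Otherwise it picks two edges independently and uniformly. If they are vertex-disjoint, it proposes a different pairing of their four endpoints. In the general case this is a uniform choice from the two other pairings, and in the bipartite case it is the other pairing that respects the bipartition. The proposal is accepted if the resulting graph is simple. We write
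\[
\eps=\frac{2\alpha}{m},\qquad q_t=e^{-\eps t}.
\]
The usual version in the general case picks a uniform pair of vertex-disjoint edges and one of the three pairings of their endpoints. It corresponds to $\alpha=\frac23+O(\Delta/m)$.

\subsection{Earlier work}
Kannan, Tetali and Vempala \cite{KTV} began the study of the mixing time. Cooper, Dyer and Greenhill \cite{CDG} proved a polynomial bound for regular graphs, and suggested that the truth is $O(n\log n)$ for fixed $d$. Polynomial bounds of large degree are known for many irregular sequences \cite{GS,EGM}, and an inverse-polynomial spectral gap for all bipartite sequences has been announced in \cite{FQW}.

The closest results are due to Tikhomirov and Youssef, and concern $d$-regular bipartite graphs. They proved that the relaxation time is $O(nd)$ for $3\le d\le n^c$, which gives mixing time $O((nd)^2\log(nd))$ \cite{TY1}. For fixed $d$ they proved that the mixing time is $O_d(n\log n)$ \cite{TY2}. Their method extends functions from simple graphs to the configuration model and compares Dirichlet forms with those of random transpositions. It loses constant factors, so it does not locate the mixing time.

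When all degrees equal one, no move is rejected. The chain is then the random transposition shuffle or the walk on perfect matchings, and cutoff is known \cite{DS,DH,OT}. To our knowledge, cutoff was not known for $d$-regular graphs with any $d\ge3$, in either case, and the bound $O(n\log n)$ was not known in the general case.

\subsection{Main results}
In the statements below, $\delta>0$ is a sufficiently small absolute constant, $m$ is sufficiently large, $\Delta\le m^\delta$, and the initial graph $G_0$ is arbitrary. We do not optimize $\delta$, and our results say nothing about dense graphs. For an edge $e=uv$ of $G_0$, put $\lambda_e=d_ud_v/D$.

\begin{thm}\label{thm:profile}
For every $t\ge0$,
\[
\left|\,\dtv(\cL(G_t),\pi)-\dtv\Bigl(\bigotimes_{e\in E(G_0)}\Pois(\lambda_e+q_t),\ \bigotimes_{e\in E(G_0)}\Pois(\lambda_e)\Bigr)\right|\le m^{-\delta}.
\]
\end{thm}

\begin{cor}\label{cor:cutoff}
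\begin{enumerate}
\item Let $t_*=t_*(G_0)$ solve $\sum_e(\sqrt{\lambda_e+q_{t_*}}-\sqrt{\lambda_e})^2=1$. Then $\log(m/(5\Delta))\le\eps t_*\le\log m$, and for $u\ge0$,
\begin{align*}
\dtv(\cL(G_t),\pi)&\le e^{-u/2}+m^{-\delta}&&\text{if } t\ge t_*+u/\eps,\\
\dtv(\cL(G_t),\pi)&\ge1-\exp(-e^u/2)-m^{-\delta}&&\text{if } t\le t_*-u/\eps.
\end{align*}
Thus there is cutoff with window $O(m)$ from every initial graph, and also for the worst-case distance.
\item Consider $d$-regular graphs on $n$ vertices, with $d\le n^\delta$. Put $\lambda=d^2/2$ in the general case and $\lambda=d^2$ in the bipartite case. For fixed $c\in\mathbb R$ and $t=\lfloor\frac{dn}{4\alpha}(\log n+c)\rfloor$,
\[
\dtv(\cL(G_t),\pi)=\dtv\bigl(\Pois(\lambda+\tfrac d2e^{-c}),\Pois(\lambda)\bigr)+o(1).
\]
If $d\to\infty$, the limit is $2\Phi\bigl(de^{-c}/(4\sqrt\lambda)\bigr)-1$, where $\Phi$ is the standard normal distribution function.
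\end{enumerate}
\end{cor}

The natural stopping time for this chain is
\[
\tau=\min\{t\ge0:E(G_0)\cap E(G_1)\cap\dots\cap E(G_t)=\varnothing\}.
\]
Before time $\tau$ the current graph shares an edge with $G_0$. When the degrees are bounded, a uniform graph avoids $G_0$ with probability bounded away from zero (see Lemma~\ref{lem:mckay}). In that regime the chain cannot be mixed before $\tau$, so the next theorem is sharp.

\begin{thm}\label{thm:hitting}
We have $\dtv(\cL(G_\tau),\pi)\le m^{-\delta}$.
\end{thm}

Both theorems follow from an approximation of the whole law of $G_t$, in the spirit of \cite{JS,JN}.

\begin{defn}
Keep each edge of $G_0$ independently with probability $q_t$. Then choose a uniform element of the state space among those that contain the kept edges. Let $\nu_t$ be the law of the result.
\end{defn}

\begin{thm}\label{thm:approx}
If $\eps t\ge0.96\log m$, then $\dtv(\cL(G_t),\nu_t)\le m^{-\delta}$.
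\end{thm}

Section~\ref{sec:compare} contains the comparison. We plant a Poisson number of loops and double edges in the current graph, and show that the resulting law nearly evolves by random transpositions. Passing to multigraphs is also the starting point of \cite{TY1}, and removing defects by random switchings goes back to McKay \cite{McK85} (see also \cite{Jan}). The new point is that we compare the two evolutions directly in $\ell^1$. The error is measured by how much the law changes under one random transposition, and entropy makes this polynomially small.

Section~\ref{sec:statistic} shows that the untouched edges are an approximate sufficient statistic and proves Theorem~\ref{thm:approx}. It uses the reduction to cycle types familiar from \cite{BSZ,BS}, and a version of Broder's marking argument (see \cite{Dia,JS,JN}). Sections~\ref{sec:profile} and~\ref{sec:hitting} deduce the profile and the hitting-time theorem.

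Throughout, $C$ denotes an absolute constant whose value may change. We assume $\delta\le0.01$. Every final error has the form $C\Delta^Cm^{-c}$ with an absolute $c>0$, so it is at most $m^{-\delta}$ once $\delta$ is small and $m$ is large.

\section{Comparison with the random transposition walk}\label{sec:compare}
This section has three steps. We first lift the chain to half-edges and study the operation of planting one edge. We then prove the approximate commutation relation. Finally we show that planting can be undone, which gives the comparison in Corollary~\ref{cor:compare}.

\subsection{Set-up}
Attach $d_v$ half-edges to each vertex $v$, and write $v(a)$ for the vertex of the half-edge $a$. In the general case the $2m$ half-edges form one \emph{class}. In the bipartite case they form two classes, one for each side. Each class has size $D$. We write $c\sim a$ if $a$ and $c$ are in the same class. All permutations below preserve the classes.

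A \emph{pair} is a set of two half-edges, taken from different classes in the bipartite case. Let $\cM$ be the set of partitions of the half-edges into pairs, and let $x(a)$ be the partner of $a$ in $x\in\cM$. Each $x$ defines a multigraph. Let $\Omega\subset\cM$ be the set on which this multigraph is simple. Every simple graph has the same number of lifts to $\Omega$.

Permutations act on $\cM$ by relabeling. The distance between two elements of $\cM$ is the least number of transpositions taking one to the other. It is at most $m$. Let $W$ be the corresponding Wasserstein distance: $W(\mu,\mu')$ is the least expected distance over couplings of $\mu$ and $\mu'$.

Maps and Markov kernels act on signed measures by push-forward, so they are contractions for the $\ell^1$ norm $\|\cdot\|$. In identities between measures or operators, $O(\cdot)$ refers to this norm or to the operator norm. With the convention $(a\,a)=\mathrm{id}$, put
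\[
S_a=\frac1D\sum_{c\sim a}(a\,c),\qquad Q=\frac1{2D}\sum_\sigma(\sigma-1)=\frac14\sum_a(S_a-1),
\]
where $\sigma$ ranges over transpositions. Thus $S_a$ is the star transposition kernel with hub $a$, and $Q$ generates random transpositions. The operator $Q$ commutes with every permutation, and hence with every $S_a$.

Fix a lift $x_0$ of $G_0$. At each step, with probability $\alpha$, draw a uniform half-edge $a$ and a uniform $c\sim a$. We call $a$ and $c$ the \emph{picks}. The walk $Y_t$ applies $(a\,c)$. The walk $X_t$ applies $(a\,c)$ only if the result lies in $\Omega$. Both start at $x_0$, and $X_t$ projects to $G_t$. Their kernels are
\[
P=1+\eps Q,\qquad P_\Omega=1+\eps Q_\Omega,\qquad Q_\Omega=\frac1{2D}\sum_\sigma(\sigma_\Omega-1),
\]
where $\sigma_\Omega$ is the involution of $\Omega$ that sends $x$ to $\sigma x$ if $\sigma x\in\Omega$ and fixes $x$ otherwise.

The new pairs of $(a\,c)x$ are $\{a,x(c)\}$ and $\{c,x(a)\}$. Suppose that $x\in\Omega$, that $v(x(c))$ is at distance at least $2$ from $v(a)$, and that $v(c)$ is at distance at least $2$ from $v(x(a))$. Then the new graph is simple and lacks the edge $v(a)v(x(a))$. Consequently, for $x\in\Omega$ and any $a$,
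\begin{equation}\label{eq:legal}
\text{all but at most $4\Delta^2$ choices of $c$ give an accepted move that removes the edge of $a$.}
\end{equation}

We measure the roughness of a probability measure $\mu$ on $\cM$ by
\[
r_a(\mu)=\frac1D\sum_{c\sim a}\|(a\,c)\mu-\mu\|,\qquad \rho(\mu)=\frac1m+\frac1{2m}\sum_ar_a(\mu).
\]
Note that $\|S_a\mu-\mu\|\le r_a(\mu)$. Measures on $\Omega$ are extended by zero to $\cM$.

\subsection{Planting and star transpositions}
For a pair $e=\{a,b\}$, define $\Gamma_ex=(a\ x(b))\,x$. If $e\in x$, this is $x$. Otherwise it replaces $\{a,x(a)\}$ and $\{b,x(b)\}$ by $e$ and $\{x(a),x(b)\}$. The preimages of a matching $z\ni e$ are the distinct matchings $(a\,c)z$ with $c\sim a$ and $c\ne b$. Hence
\begin{equation}\label{eq:plant}
(\Gamma_e\mu)(z)=\one_e(z)\sum_{c\sim a,\ c\ne b}\mu\bigl((a\,c)z\bigr),
\end{equation}
where $\one_e(z)$ indicates that $e\in z$. Up to normalization and one omitted term, planting is a star transposition followed by a restriction.

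A transposition that avoids $e$ commutes with $\Gamma_e$. Therefore
\begin{equation}\label{eq:starcomm}
S_a\Gamma_e=\Gamma_eS_a+O(1/m)\qquad\text{if }a\notin e.
\end{equation}
If $e$ and $e'$ are disjoint, then $\Gamma_e$ and $\Gamma_{e'}$ commute. Indeed, either composition contains $e$ and $e'$, and joins the two ends of each maximal alternating path of $x\cup\{e,e'\}$. For a set $p$ of disjoint pairs we write $\Gamma_p=\prod_{e\in p}\Gamma_e$.

The next lemma says that, for a smooth measure, planting is close to conditioning and is undone by one star transposition.

\begin{lem}\label{lem:plant}
Let $\mu$ be a probability measure on $\cM$.
\begin{enumerate}
\item $\sum_e\|\Gamma_e\mu-D\one_e\mu\|\le Cm^2\rho(\mu)$, where the sum is over all pairs.
\item For every pair $e=\{a,b\}$, we have $\|S_a\Gamma_e\mu-\mu\|\le r_a(\mu)+r_b(\mu)+C/m$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum in \eqref{eq:plant} has $D'\in\{D-1,D\}$ terms. Each $z$ contains exactly one pair through $a$, so
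\[
\sum_{e\ni a}\|\Gamma_e\mu-D'\one_e\mu\|\le\sum_z\sum_{c\sim a}|\mu((a\,c)z)-\mu(z)|=Dr_a(\mu).
\]
Summing over $a$ and using $\sum_e\|\one_e\mu\|=m$ proves the first claim.

For the second, let $x$ have law $\mu$, let $c\sim a$ be uniform and independent of $x$, and put $y=(a\,c)x$. If $c\notin\{a,b,x(a),x(b)\}$, then
\[
(a\,c)\,\Gamma_ex=(b\ y(c))\,y.
\]
When $e\notin x$, both sides contain $\{b,c\}$, $\{a,x(c)\}$ and $\{x(a),x(b)\}$, and agree with $x$ elsewhere. When $e\in x$, both sides equal $y$. The excluded values of $c$ have probability at most $4/D$.

The joint law of $(y,c)$ is at distance $r_a(\mu)$ from the product of $\mu$ and the uniform law. Under that product, $y(c)$ is uniform on the class of $b$ and independent of $y$, so $(b\ y(c))y$ has law $S_b\mu$. Finally, $\|S_b\mu-\mu\|\le r_b(\mu)$.
\end{proof}

Smooth measures also produce few short cycles. Let $s(x)$ be the number of edges of $x$ that lie on a cycle of length $3$ or $4$.

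\begin{lem}\label{lem:short}
If $f$ is a probability measure on $\Omega$, then $\E_f\,s(x)\le C\Delta^5m\rho(f)$.
\end{lem}

\begin{proof}
Let $A_a$ be the event that the edge of $a$ lies on such a cycle. Let $x\in\Omega$, and suppose $v(c)$ is at distance at least $5$ from $v(a)$. We claim that $(a\,c)x\notin A_a$. A short cycle through the new edge of $a$ would have to use both new edges. The rest of the cycle would then join $v(a)$ to $v(x(a))$, and $v(c)$ to $v(x(c))$, without using the two removed edges. Since $x$ is simple, each of these paths has length at least $2$, which is impossible.

It follows that $f(A_a)\le(S_af)(A_a)+r_a(f)\le C\Delta^5/m+r_a(f)$. Now sum over $a$.
\end{proof}

\subsection{Approximate commutation}
A \emph{pattern} is either a set $\{e\}$ whose pair has both ends at one vertex, or a set $\{e,e'\}$ of two disjoint pairs joining the same two distinct vertices. Thus $\Omega$ consists of the matchings that contain no pattern. Give the pattern $p$ the weight $w_p=D^{-|p|}$, and let $V(p)$ be its set of half-edges. A pair lies in at most $\Delta^2$ patterns of size two. Hence, for every half-edge $a$,
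\begin{equation}\label{eq:spread}
\sum_{p:\,a\in V(p)}w_p\le\frac{2\Delta^2}{D},\qquad\text{and so}\qquad w:=\sum_pw_p\le4\Delta^2.
\end{equation}
Define
\[
A=\sum_pw_p(\Gamma_p-1),\qquad K=e^A,\qquad B=\sum_pw_p\sum_{e\in p}(\Gamma_p-\Gamma_{p\setminus e}).
\]
The Markov kernel $K$ plants a $\Pois(w)$ number of independent patterns, each chosen with probability $w_p/w$. The operator $B$ arises twice: as a commutator, and as the effect of the rejected moves. The two contributions will cancel.

\begin{lem}\label{lem:commutator}
For every probability measure $\mu$ on $\cM$,
\[
QK\mu=KQ\mu-KB\mu+O(\Delta^4\rho(\mu)).
\]
\end{lem}

\begin{proof}
Fix a pattern $p$. Transpositions that avoid $V(p)$ commute with $\Gamma_p$. The other terms of $Q$ add up to $\frac12\sum_{a\in V(p)}(S_a-1)+O(1/m)$. Thus
\[
(Q\Gamma_p-\Gamma_pQ)\mu=\frac12\sum_{a\in V(p)}\bigl[(S_a-1)\Gamma_p\mu-\Gamma_p(S_a-1)\mu\bigr]+O(1/m).
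\]
The second term in the bracket has norm at most $r_a(\mu)$. If $a\in e=\{a,b\}\in p$, then \eqref{eq:starcomm} and Lemma~\ref{lem:plant}(2) give
\[
S_a\Gamma_p\mu=\Gamma_{p\setminus e}S_a\Gamma_e\mu+O(1/m)=\Gamma_{p\setminus e}\mu+O\bigl(r_a(\mu)+r_b(\mu)+1/m\bigr).
\]
Multiplying by $w_p$, summing over $p$ and using \eqref{eq:spread}, we obtain
\begin{equation}\label{eq:QA}
(QA-AQ)\mu=-B\mu+O(\Delta^2\rho(\mu)).
\end{equation}

Two more facts are needed. First, all but an $O(1/m)$ fraction of transpositions commute with $\Gamma_p$, so $\rho(\Gamma_p\mu)\le\rho(\mu)+C/m$. By convexity, $\rho(e^{uA}\mu)\le C\Delta^2\rho(\mu)$ for $0\le u\le1$. Second, the plantings of disjoint patterns commute, so \eqref{eq:spread} gives $AB-BA=O(\Delta^4/m)$.

For any operator $T$,
\[
Te^{uA}-e^{uA}T=\int_0^ue^{(u-u')A}(TA-AT)e^{u'A}\,du'.
\]
Taking $T=B$ shows that $Be^{uA}=e^{uA}B+O(\Delta^4/m)$. Taking $T=Q$ and $u=1$, and applying \eqref{eq:QA} to $e^{u'A}\mu$, proves the lemma.
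\end{proof}

\begin{lem}\label{lem:reject}
For every probability measure $f$ on $\Omega$, we have $Qf=Q_\Omega f+Bf+O(\Delta^7\rho(f))$.
\end{lem}

\begin{proof}
Define
\[
B'f=\frac1D\sum_p\sum_{e\in p}(\Gamma_e-1)(\one_{p\setminus e}f),
\]
with $\one_\varnothing=1$. Since $B=\sum_pw_p\sum_{e\in p}(\Gamma_e-1)\Gamma_{p\setminus e}$, the loop terms of $Bf$ and $B'f$ agree. For the other terms, Lemma~\ref{lem:plant}(1) gives
\[
\|B'f-Bf\|\le\frac{2\Delta^2}{D^2}\sum_{e'}\|D\one_{e'}f-\Gamma_{e'}f\|\le C\Delta^2\rho(f).
\]

Fix $x\in\Omega$. Each matching $z$ at distance one from $x$ arises from exactly two transpositions. Summing over these $z$, we have
\[
(Q-Q_\Omega)\delta_x=\frac1D\sum_z\one_{\{z\notin\Omega\}}(\delta_z-\delta_x),\qquad
B'\delta_x=\frac1D\sum_zk(z)(\delta_z-\delta_x).
\]
Here $k(z)$ is the number of patterns in $z$ that use exactly one of its two new pairs.

Say that $z$ replaces the edges $uu'$ and $vv'$ by $uv$ and $u'v'$. Because $x$ is simple, the new edges cannot be parallel to each other, they cannot both be loops, and each lies in at most one pattern. Thus $k(z)\le2$, and $z\notin\Omega$ exactly when $k(z)\ge1$.

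If $k(z)=2$, then $uu'$ and $vv'$ lie on a common triangle or $4$-cycle of $x$. The first occurs when one new edge is a loop, and the second when both repeat existing edges. There are at most $C\Delta^2s(x)$ such $z$. Hence $\|(Q-Q_\Omega-B')f\|\le C\Delta^2\E_fs(x)/m$, and Lemma~\ref{lem:short} completes the proof.
\end{proof}

Combining the two lemmas gives the relation we were after.

\begin{prop}\label{prop:intertwine}
For every probability measure $f$ on $\Omega$,
\[
\|PKf-KP_\Omega f\|=\eps\|QKf-KQ_\Omega f\|\le C\eps\Delta^7\rho(f).
\]
\end{prop}

\subsection{Removing the planted patterns}
Fix an order on the half-edges, and let $a(e)$ be the smaller element of the pair $e$. Define a Markov kernel $J$ on $\cM$ as follows. Given $z$, list the pairs $e$ that belong to a pattern contained in $z$, and apply the kernels $S_{a(e)}$ in order.

\begin{lem}\label{lem:recover}
For every probability measure $f$ on $\Omega$, we have $\|JKf-f\|\le C\Delta^C\rho(f)$.
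\end{lem}

\begin{proof}
Let $x$ have law $f$, and let $z$ be obtained by planting the random patterns of $K$ in $x$. Each pattern uses one or two vertices. Let $\mathcal E$ be the event that all these vertices, listed with multiplicity, are at mutual distance at least $4$ in $x$, and that none lies on a triangle.

By \eqref{eq:spread}, the expected number of close vertices belonging to different patterns is at most $C\Delta^C/m$, and the expected number of patterns that meet a triangle is at most $C\Delta^C\E_fs(x)/m$. There are at most $C\Delta^Cm$ patterns of size two whose vertices are within distance $3$, and each has weight $D^{-2}$. Lemma~\ref{lem:short} therefore gives $\bbP(\mathcal E^c)\le C\Delta^C\rho(f)$.

On $\mathcal E$, the plantings act on disjoint neighborhoods. Planting a loop at $u$ adds one edge between two nonadjacent neighbors of $u$. Planting a double edge $uv$ adds two different edges between the neighborhoods of $u$ and $v$, which were disjoint and not joined by an edge. So the planted patterns are the only patterns in $z$.

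Up to an error $C\bbP(\mathcal E^c)$, we may thus replace $JKf$ by an average of the measures
\[
S_{a(e_j)}\cdots S_{a(e_1)}\Gamma_{e_j}\cdots\Gamma_{e_1}f,
\]
where $e_1,\dots,e_j$ are the planted pairs and are disjoint. By \eqref{eq:starcomm}, such a measure equals $(S_{a(e_j)}\Gamma_{e_j})\cdots(S_{a(e_1)}\Gamma_{e_1})f+O(j^2/m)$. By telescoping and Lemma~\ref{lem:plant}(2), its distance from $f$ is at most
\[
\sum_{i=1}^j\sum_{a\in e_i}r_a(f)+Cj^2/m.
\]
The expectation of this bound is at most $C\Delta^4\rho(f)$, by \eqref{eq:spread}.
\end{proof}

Let $\kappa(T)=\|P^T\delta_z-P^T\delta_{z'}\|$, where $z,z'\in\cM$ are at distance one. Permutations act transitively on such ordered couples and commute with $P$, so $\kappa(T)$ does not depend on the choice. By the triangle inequality, $\|P^T\mu-P^T\mu'\|\le\kappa(T)W(\mu,\mu')$.

\begin{cor}\label{cor:compare}
Let $(f_u)_{u\ge s}$ and $(f'_u)_{u\ge s}$ be probability measures on $\Omega$ that evolve by $P_\Omega$, and put $\rho_u=\rho(f_u)+\rho(f'_u)$. For $t\ge s$,
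\[
\|f_t-f'_t\|\le\kappa(t-s)\bigl(W(f_s,f'_s)+16\Delta^2\bigr)+C\Delta^C\Bigl(\rho_t+\eps\sum_{u=s}^{t-1}\rho_u\Bigr).
\]
\end{cor}

\begin{proof}
Lemma~\ref{lem:recover} gives $\|f_t-f'_t\|\le\|Kf_t-Kf'_t\|+C\Delta^C\rho_t$. Iterating Proposition~\ref{prop:intertwine} gives
\[
\|Kf_t-P^{t-s}Kf_s\|\le C\eps\Delta^7\sum_{u=s}^{t-1}\rho(f_u),
\]
and likewise for $f'$. Finally, $W(K\mu,\mu)\le2w\le8\Delta^2$ for every $\mu$.
\end{proof}

\section{Untouched edges as an approximate sufficient statistic}\label{sec:statistic}
We now supply the inputs to Corollary~\ref{cor:compare}. We show that at a time near $\frac34\eps^{-1}\log m$, the chain is within a few switches of a matching that is uniform given its untouched edges. We then bound $\rho$ and $\kappa$ by entropy. Last, we show that conditional uniformity persists as the remaining edges are touched.

\subsection{Untouched set notation}
Let $U_t\subset x_0$ be the set of initial pairs that contain no pick from the first $t$ steps. Both $X_t$ and $Y_t$ contain $U_t$. For a set $U$ of disjoint pairs, let $\cM_U$ and $\Omega_U$ be the matchings in $\cM$ and $\Omega$ that contain $U$. Let $\bar\pi_U$ and $\pi_U$ be the uniform measures on these sets, and write $\bar\pi=\bar\pi_\varnothing$. Put
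\[
\bar\theta_t=\E\,\bar\pi_{U_t},\qquad\theta_t=\E\,\pi_{U_t}.
\]
The measure $\pi_U$ projects to the uniform measure on graphs that contain the edges of $U$.

\begin{lem}\label{lem:U}
If $\eps t\le2\log m$, then $\E|U_t|\le Cmq_t$ and $\E|U_t|^2\le C(m^2q_t^2+mq_t)$. If $\eps t\ge0.96\log m$, then $U_t$ is within total variation distance $Cm^{-1/3}$ of the set that keeps each pair of $x_0$ independently with probability $q_t$.
\end{lem}

\begin{proof}
The two picks fall in independent uniform pairs of $x_0$. So $j$ given pairs are missed in one step with probability $1-j\eps+\alpha j^2/m^2$. The cases $j=1,2$ give the moment bounds.

The set $U_t$ is the set of empty bins after $2\,\mathrm{Bin}(t,\alpha)$ balls are thrown into $m$ bins. The independent set arises in the same way from $\Pois(2\alpha t)$ balls. Use one sequence of balls for both. The two counts have mean $\eps mt$ and variance $O(t)$. They both exceed $0.9\eps mt$ except with probability $C/t$, and after that many balls each further ball lands in an empty bin with probability at most $e^{-0.9\eps t}$. The sets therefore differ with probability at most $C/t+C\sqrt t\,e^{-0.9\eps t}\le Cm^{-1/3}$.
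\end{proof}

We use McKay's enumeration formula in the following form.

\begin{lem}[{\cite{McK84,McK85}}]\label{lem:mckay}
Suppose $\Delta^2=o(m)$. Let $F$ be a graph on the same vertices with maximum degree at most $\Delta$, respecting the bipartition if there is one. A uniform element of $\cM$ is simple and has no edge of $F$ with probability
\[
\exp\Bigl(-\Lambda-\sum_{uv\in F}\frac{d_ud_v}{D}+O(\Delta^4/m)\Bigr).
\]
In the general case $\Lambda=\xi+\xi^2$, where $\xi=\sum_vd_v(d_v-1)/(4m)$. In the bipartite case $\Lambda=\xi_1\xi_2/(2m^2)$, where $\xi_i$ is the sum of $d_v(d_v-1)$ over side $i$.
\end{lem}

Let $U$ be a set of at most $m/2$ disjoint pairs that contains no pattern. Deleting its half-edges changes $\Lambda$ and the sum over $F$ by $O(\Delta^2|U|/m)$. Applying the lemma to the remaining half-edges, with $F$ the graph of $U$, gives
\begin{equation}\label{eq:count}
\frac{|\Omega_U|}{|\cM_U|}=\exp\Bigl(-\Lambda+O\bigl(\Delta^4(1+|U|)/m\bigr)\Bigr).
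\end{equation}
If the edges of $U$ belong to $G_0$, we may instead take $F=G_0$. This counts the elements of $\Omega_U$ that share no further edge with $G_0$, and multiplies the right side of \eqref{eq:count} by $\exp(-\sum_e\lambda_e)$.

\subsection{Transport estimates}
The union of $Y_t$ and $x_0$ is a collection of alternating cycles. The \emph{length} of such a cycle is the number of pairs of $x_0$ in it, so a common pair is a cycle of length one. Let $\ell_t$ be the number of cycles.

\begin{lem}\label{lem:cycles}
If $\eps s\le\log m$, there is a time $t\in[s,s+m)$ with
\[
\E(\ell_t-|U_t|)\le C(mq_s^{1.4}+\log m).
\]
\end{lem}

\begin{proof}
If the picks lie in different cycles, those cycles merge. Otherwise their cycle either splits in two or keeps its length. Given one pick, at most four values of the other split off a cycle of length $j$. So one step creates on average at most $C/m$ cycles of length $j$ by splitting.

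Let $n_t$ be the number of cycles of length one, and put $\ell'_t=\ell_t-n_t$. A cycle of length one outside $U_t$ was either created by a split, or received both picks of some step. Hence $\E(n_t-|U_t|)\le C\log m$ in our range of times. Since $n_t\le m$, Lemma~\ref{lem:U} gives
\begin{equation}\label{eq:nt}
\E n_t^2/m\le C(mq_t^2+\log m).
\end{equation}

Let $\Psi_t$ be the sum of the reciprocal lengths of the cycles of length at least two. Then $\Psi_t\le\ell'_t/2$. Splits increase $\Psi_t$ by at most $C\eps\log m$ per step on average. Merging two cycles of length one increases it by $\frac12$, and happens with probability at most $\eps n_t^2/m$. Merging a cycle of length one with a longer cycle decreases it.

Merging cycles of lengths $k,k'\ge2$ decreases $\Psi_t$ by
\[
\frac1k+\frac1{k'}-\frac1{k+k'}\ge\frac34\Bigl(\frac1k+\frac1{k'}\Bigr).
\]
Each ordered couple of such cycles is picked with probability $\alpha kk'/m^2$. Summing over couples, the expected decrease is at least $\frac34\eps(\ell'_t-1)(1-n_t/m)$. Also $\frac34\ell'_tn_t/m\le\ell'_t/20+Cn_t^2/m$, as one sees by considering $n_t\le m/15$ and $n_t>m/15$ separately. Together with \eqref{eq:nt}, this gives
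\begin{equation}\label{eq:drift}
\E\Psi_{t+1}-\E\Psi_t\le-0.7\eps\,\E\ell'_t+C\eps(mq_t^2+\log m).
\end{equation}

Since $\ell'_t\ge2\Psi_t$ and $\Psi_0=0$, iteration yields $\E\Psi_s\le C(mq_s^{1.4}+\log m)$. Now sum \eqref{eq:drift} over $s\le t<s+m$. Since $\eps m\ge\frac12$, some $t$ in this range has $\E\ell'_t\le C(mq_s^{1.4}+\log m)$. Finally, $\ell_t-|U_t|=\ell'_t+(n_t-|U_t|)$.
\end{proof}

\begin{lem}\label{lem:transport}
The following bounds hold.
\begin{enumerate}
\item $W(\cL(Y_t),\bar\theta_t)\le\E(\ell_t-|U_t|)+1+\log m$, and $W(\bar\theta_t,\bar\pi)\le\E|U_t|$.
\item $W(\cL(X_t),\cL(Y_t))\le C\Delta^2t/m$.
\item $W(\pi_U,\bar\pi_U)\le C\Delta^2\log m$ for every $U\subset x_0$ with $|U|\le m/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $U_t=U$. The law of $Y_t$ is then invariant under the permutations that preserve both $x_0$ and $U$. Merge the cycles outside $U$ by uniformly chosen merging transpositions until one remains. This takes at most $\ell_t-|U|$ steps and preserves the invariance. The group acts transitively on the possible outcomes, so the outcome is uniform among them. The same procedure applied to $\bar\pi_U$ gives the same law, and under $\bar\pi_U$ the expected number of cycles outside $U$ is at most $1+\log m$. This proves the first bound in (1). The second holds because $\Gamma_U\bar\pi=\bar\pi_U$, by \eqref{eq:plant}.

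Deleting one factor from a product of transpositions changes the product by one transposition. So, with the same picks, the distance between $X_t$ and $Y_t$ is at most the number of rejected moves. Now (2) follows from \eqref{eq:legal}.

For (3), consider the $k\ge m/2$ half-edges of one class that lie outside $U$. Start from a sample of $\pi_U$, and apply $\lceil2k\log k\rceil$ random transpositions of these half-edges, once with rejection and once without. With rejection, the law stays $\pi_U$. Without it, the law comes within $Ck^{-3}$ of $\bar\pi_U$ in total variation. Here we use the theorem of Diaconis and Shahshahani \cite{DS,Dia}: after $\frac12k\log k+uk$ steps, the random transposition walk on $k$ points is within $Ce^{-2u}$ of uniform. By \eqref{eq:legal}, the expected number of rejections is at most $C\Delta^2\log m$.
\end{proof}

\subsection{Smoothness from entropy}
\begin{lem}\label{lem:entropy}
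Let $(f_u)_{u\ge s}$ evolve by $P_\Omega$. For $t>s$,
\[
\sum_{u=s}^{t-1}\rho(f_u)\le C\sqrt{(t-s)\bigl(1+W(f_s,\bar\pi)\bigr)\log m}+C\Delta^2\,\frac{t-s}{m}.
\]
The same bound holds for measures evolving by $P$, with $\Delta^2$ replaced by $1$.
\end{lem}

\begin{proof}
Let $H$ denote Shannon entropy. Couple $x\sim f_s$ and $y\sim\bar\pi$ optimally. Given $x$, the matching $y$ is specified by its distance $j$ from $x$ and a list of $j$ transpositions. Hence
\begin{equation}\label{eq:deficit}
\log|\cM|-H(f_s)\le H(y\mid x)\le C\bigl(1+W(f_s,\bar\pi)\bigr)\log m.
\end{equation}

Write $\sigma=(a\,c)$ for the transposition formed by two random picks. Then $f_{u+1}=(1-\alpha)f_u+\alpha\,\E\,\sigma_\Omega f_u$, and every component of this mixture has entropy $H(f_u)$. So the increase in entropy equals the average relative entropy of the components with respect to $f_{u+1}$. Pinsker's inequality gives
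\[
H(f_{u+1})-H(f_u)\ge\tfrac18\bigl(\|f_u-f_{u+1}\|^2+\E\|\sigma_\Omega f_u-f_{u+1}\|^2\bigr)\ge\tfrac1{16}\bigl(\E\|\sigma_\Omega f_u-f_u\|\bigr)^2.
\]
By \eqref{eq:legal}, $\rho(f_u)\le\E\|\sigma_\Omega f_u-f_u\|+C\Delta^2/m$. Sum over $u$, and use Cauchy--Schwarz and \eqref{eq:deficit}. The proof for $P$ is the same, with no rejections.
\end{proof}

\begin{lem}\label{lem:kappa}
If $\eps T\ge\frac15\log m$, then $\kappa(T)\le Cm^{-1/12}$.
\end{lem}

\begin{proof}
Since $P$ commutes with permutations, $\sigma P^u\delta_{x_0}=P^u\delta_{\sigma x_0}$. Thus $\|\sigma P^u\delta_{x_0}-P^u\delta_{x_0}\|=\kappa(u)$ for every transposition $\sigma$ that moves $x_0$. It follows that $\kappa(u)\le2\rho(\cL(Y_u))$.

Lemmas~\ref{lem:U}, \ref{lem:cycles} and~\ref{lem:transport}(1) give a time $T_0$ with $\eps T_0=\frac16\log m+O(1)$ and $W(\cL(Y_{T_0}),\bar\pi)\le Cm^{5/6}$. We have $T-T_0\ge m\log m/C$. Since $\kappa$ is nonincreasing, Lemma~\ref{lem:entropy} gives
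\[
\kappa(T)\le\frac2{T-T_0}\sum_{u=T_0}^{T-1}\rho(\cL(Y_u))\le C\sqrt{\frac{m^{5/6}\log m}{T-T_0}}+\frac Cm\le Cm^{-1/12}.\qedhere
\]
\end{proof}

\subsection{The marking process}
Let $U'_0\subset x_0$ be a random set of \emph{marked} pairs. Given $U'_0$, let $X'_0$ have law $\pi_{U'_0}$. Run the chain $X'$ with kernel $P_\Omega$, and unmark a pair as soon as it contains a pick. Let $U'_t$ be the marked set at time $t$. It evolves by the same rule as $U_t$.

\begin{lem}\label{lem:marking}
For every almost surely finite time $T$ determined by the process $(U'_t)$,
\[
\|\cL(X'_T)-\E\,\pi_{U'_T}\|\le C\Delta^4\,\E(1+|U'_0|)^2/m.
\]
\end{lem}

\begin{proof}
Condition on $U'_0$ and on the following record of every step: whether picks were made, their class, and the identity of any pick that lies in a marked pair. This record determines $(U'_t)$ and $T$. Given the record, the remaining picks are independent and uniform among the unmarked half-edges of their class. We bound the error of each step when it is applied to $\pi_U$, where $U$ is the current marked set. These errors add, because Markov kernels are contractions.

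A step with no marked pick is an average of involutions of $\Omega_U$, so it preserves $\pi_U$.

Suppose there is exactly one marked pick, $a\in e=\{a,b\}$. We claim that the step takes $\pi_U$ to within $C\eta$ of $\pi_{U\setminus e}$, where $\eta=\Delta^4(1+|U|)/m$. We may assume that $\eta$ is small. The other pick $c$ is uniform on a set of size $D_U\ge m/2$. The map $(x,c)\mapsto y=(a\,c)x$ is injective on $\Omega_U$, since $c=y(b)$. By \eqref{eq:legal}, the move is accepted with probability at least $1-4\Delta^2/D_U$. Each accepted outcome lies in $\Omega_{U\setminus e}$ and has probability at least $1/(D_U|\Omega_U|)$. Since $|\cM_{U\setminus e}|=(D_U+1)|\cM_U|$, equation \eqref{eq:count} gives
\[
|\Omega_{U\setminus e}|=(1+O(\eta))D_U|\Omega_U|.
\]
This proves the claim. There are at most $|U'_0|$ steps of this kind.

A step with two marked picks has error at most $2$. Given $U'_0$, the expected number of these steps is at most
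\[
\sum_t\frac{\E|U'_t|^2}{m^2}\le\frac{|U'_0|^2}{m^2}\sum_t(1-\eps/2)^t\le\frac{C|U'_0|^2}{m}.\qedhere
\]
\end{proof}

\subsection{Deterministic-time approximation}
\begin{prop}\label{prop:main}
If $\eps t\ge0.96\log m$, then $\|\cL(X_t)-\theta_t\|\le C\Delta^Cm^{-1/13}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cycles}, there is a time $s$ with $\eps s=\frac34\log m+O(1)$ and $\E(\ell_s-|U_s|)\le C\log m$. By Lemma~\ref{lem:U}, $\E|U_s|\le Cm^{1/4}$ and $\E|U_s|^2\le Cm^{1/2}$. In particular, $m\,\bbP(|U_s|>m/2)\le C$.

For $u\ge s$, put $f_u=\cL(X_u)$ and $f'_u=P_\Omega^{u-s}\theta_s$. Passing from $f_s$ to $\cL(Y_s)$, then to $\bar\theta_s$, and then to $\theta_s$ or $\bar\pi$, Lemma~\ref{lem:transport} gives
\[
W(f_s,f'_s)\le C\Delta^2\log m,\qquad W(f_s,\bar\pi)+W(f'_s,\bar\pi)\le C\Delta^2m^{1/4}.
\]
Let $\rho_u=\rho(f_u)+\rho(f'_u)$. By Lemma~\ref{lem:entropy},
\[
\eps\sum_{s\le u\le\eps^{-1}\log m}\rho_u\le C\Delta^2m^{-1/3}.
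\]
Hence there is a time $t_1$ with $0.955\log m\le\eps t_1\le0.96\log m$ and $\rho_{t_1}\le C\Delta^2m^{-1/3}$. For large $m$ we have $\eps(t_1-s)\ge\frac15\log m$. Corollary~\ref{cor:compare} and Lemma~\ref{lem:kappa} now give
\[
\|f_{t_1}-f'_{t_1}\|\le C\Delta^2m^{-1/12}\log m+C\Delta^Cm^{-1/3}.
\]
By contraction, the same bound holds at every time $t\ge t_1$. Finally, Lemma~\ref{lem:marking}, with $U'_0$ distributed as $U_s$, gives $\|f'_t-\theta_t\|\le C\Delta^4m^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Project Proposition~\ref{prop:main} to graphs. By Lemma~\ref{lem:U}, the projection of $\theta_t$ is within $Cm^{-1/3}$ of $\nu_t$.
\end{proof}

\section{The limit profile}\label{sec:profile}
It remains to compute the distance from $\nu_t$ to $\pi$. The density of $\nu_t$ depends only on the overlap $O(G)=E(G)\cap E(G_0)$, and we show that this overlap is close to a Poisson process.

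\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Write $q=q_t$, $\gamma=mq$ and $\lambda=\sum_e\lambda_e\le\Delta^2$. Put $\Pi_q=\bigotimes_e\Pois(\lambda_e+q)$, and identify subsets of $E(G_0)$ with their indicator vectors.

First suppose that $\eps t\ge0.96\log m$, so $\gamma\le m^{0.04}$. Call $F\subset E(G_0)$ \emph{tame} if $|F|\le m^{0.1}$ and its edges are vertex-disjoint. Markov's inequality and a union bound over equal or adjacent edges show that a sample from $\Pi_0$ is a tame set except with probability $C\Delta^Cm^{-0.1}$.

A tame $F$ has $\prod_{uv\in F}d_ud_v$ lifts to a set $U$ of pairs, and each lift satisfies $|\cM_U|/|\cM|=D^{-|F|}(1+O(|F|^2/m))$. Put $\eta=\Delta^4m^{-0.8}$. Equation \eqref{eq:count} and the remark after it give
\[
\pi(F\subset E(G))=(1+O(\eta))\prod_{e\in F}\lambda_e,\qquad
\pi(O(G)=F)=(1+O(\eta))\,\Pi_0(F).
\]
If $O(G)=F$ is tame, then so are its subsets, and
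\begin{align*}
\frac{\nu_t(G)}{\pi(G)}&=\sum_{F'\subset F}\frac{q^{|F'|}(1-q)^{m-|F'|}}{\pi(F'\subset E(\,\cdot\,))}\\
&=(1+O(\eta))\,e^{-\gamma}\prod_{e\in F}\Bigl(1+\frac q{\lambda_e}\Bigr)=(1+O(\eta))\frac{\Pi_q(F)}{\Pi_0(F)}.
\end{align*}
Now $\dtv(\nu_t,\pi)=\E_\pi(1-\nu_t/\pi)^+$, and the integrand lies in $[0,1]$. Therefore
\[
\dtv(\nu_t,\pi)=\dtv(\Pi_q,\Pi_0)+O(\Delta^Cm^{-0.1}).
\]
Proposition~\ref{prop:main} and Lemma~\ref{lem:U} finish this case.

Whenever $\gamma\ge\frac12m^{0.04}$, Chebyshev's inequality for the sum of the coordinates gives
\[
1-\dtv(\Pi_q,\Pi_0)\le4(2\lambda+\gamma)/\gamma^2\le Cm^{-0.04}.
\]
This applies at $t=\lceil0.96\,\eps^{-1}\log m\rceil$ and at all earlier times. Since $\dtv(\cL(G_t),\pi)$ is nonincreasing in $t$, both distances in the theorem are within $C\Delta^Cm^{-0.04}$ of $1$ at those times.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutoff}]
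Let $h(q)=\sum_e(\sqrt{\lambda_e+q}-\sqrt{\lambda_e})^2$. The Hellinger affinity of $\Pi_q$ and $\Pi_0$ is $e^{-h(q)/2}$, so
\[
1-e^{-h(q)/2}\le\dtv(\Pi_q,\Pi_0)\le\sqrt{h(q)}.
\]
The ratio $h(q)/q=\sum_e\bigl(\sqrt{1+\lambda_e/q}+\sqrt{\lambda_e/q}\bigr)^{-2}$ increases with $q$. Hence $h(q_t)\le e^{-u}$ for $t\ge t_*+u/\eps$, and $h(q_t)\ge e^u$ for $t\le t_*-u/\eps$. Moreover,
\[
\frac{mq^2}{4(\Delta^2/m+q)}\le h(q)\le mq,
\]
so $1/m\le q_{t_*}\le5\Delta/m$. This proves (1). The worst-case cutoff is at $\max_{G_0}t_*(G_0)$.

In the regular case all $\lambda_e$ are equal, so the sum of the coordinates is a sufficient statistic for $\Pi_q$ against $\Pi_0$. Its two means are $\lambda+mq_t$ and $\lambda$, and $mq_t=\frac d2e^{-c}(1+O(1/m))$. This gives the Poisson formula in (2). The Gaussian limit follows from the local central limit theorem.
\end{proof}

\section{Hitting-time mixing}\label{sec:hitting}
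We stop the chain while many initial edges are still untouched, and replace it by the marking process. The marked edges need not be the true survivors. However, the two sets differ in so few edges that the difference disappears before either set is exhausted.

\begin{proof}[Proof of Theorem~\ref{thm:hitting}]
Put $s_1=\lceil0.96\,\eps^{-1}\log m\rceil$ and $s_2=s_1+\lceil0.02\,\eps^{-1}\log m\rceil$. Start the marking process at time $s_1$, with $U'_{s_1}$ distributed as $U_{s_1}$. Then $X'_{s_1}$ has law $\theta_{s_1}$. By Proposition~\ref{prop:main}, we can couple it with $(X_t)_{t\le s_1}$ so that $X'_{s_1}=X_{s_1}$ except with probability $C\Delta^Cm^{-1/13}$. Use the same fresh picks for both chains after time $s_1$.

Let $\tau'$ be the first time $t\ge s_1$ at which $U'_t$ is empty. Lemmas~\ref{lem:U} and~\ref{lem:marking} give
\begin{equation}\label{eq:aux}
\|\cL(X'_{\tau'})-\pi_\varnothing\|\le C\Delta^4m^{-0.9}.
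\end{equation}
It suffices to show that $\tau=\tau'$ with high probability. We work on the event $X'_{s_1}=X_{s_1}$, and identify marked pairs with their edges. Put
\[
O=E(G_{s_1})\cap E(G_0),\qquad V=\bigcap_{t\le s_1}E(G_t).
\]
Both $V$ and $U'_{s_1}$ are subsets of $O$.

\smallskip
\noindent\emph{The edges on which the sets disagree.}
Each edge of $O\setminus V$ was created at some step. Given one pick, at most $2\Delta^2$ values of the other create an edge of $G_0$. Hence $\E|O\setminus V|\le C\Delta^2\log m$.

Except with probability $Cm^{-0.4}$, we have $|U'_{s_1}|\le m^{1/2}$. For such a marked set $U$, equation \eqref{eq:count} shows that any given pair outside $U$ is present under $\pi_U$ with probability at most $C/m$. An edge of $G_0$ has at most $\Delta^2$ lifts. So the conditional expectation of $|O\setminus U'_{s_1}|$ is at most $C\Delta^2$.

By \eqref{eq:legal}, a given edge of the current graph is removed at each step with probability at least $\eps/2$. It therefore survives from $s_1$ to $s_2$ with probability at most $m^{-0.01}$. Except with probability $C\Delta^2m^{-0.01}\log m$, every edge of $(O\setminus V)\cup(O\setminus U'_{s_1})$ is removed at some time in $(s_1,s_2]$.

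\smallskip
\noindent\emph{The marked edges.}
A marked edge cannot be removed without losing its mark. Conversely, by \eqref{eq:legal}, a given marked edge is picked without being removed with probability at most $C\Delta^2/m^2$ per step. It stays marked for at most $2/\eps$ steps on average. So, except with probability $C\Delta^2m^{-0.96}$, every marked edge is removed at the step at which it loses its mark. Also $U'_{s_2}$ has the law of $U_{s_2}$, and Lemma~\ref{lem:U} gives
\[
\bbP(U'_{s_2}=\varnothing)\le\exp(-mq_{s_2})+Cm^{-1/3}\le Cm^{-1/3}.
\]

Suppose that none of these exceptional events occurs. For every $t\ge s_2$, both $U'_t$ and $\bigcap_{u\le t}E(G_u)$ are then equal to the set of edges of $O$ that are not removed during $(s_1,t]$. This set is nonempty at $t=s_2$. Hence $\tau=\tau'$ and $X_\tau=X'_{\tau'}$. Projecting \eqref{eq:aux} to graphs, we conclude that
\[
\dtv(\cL(G_\tau),\pi)\le C\Delta^Cm^{-0.01}\log m\le m^{-\delta}.\qedhere
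\]
\end{proof}

\end{document}
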